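\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\newcommand{\half}{\tfrac12}

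\begin{document}

\title{Non-vanishing of quadratic twists in every even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\pi$ be a cuspidal automorphic representation of $\GL_{2n}(\A_\Q)$ that is self-dual of symplectic type, and let $\chi_d$ be the character of $\Q(\sqrt d)$. This paper is about the central values $L(\half,\pi\otimes\chi_d)$. They are expected to be non-zero for infinitely many squarefree $d$ unless root numbers forbid it.

For $n=1$ this is a theorem of Waldspurger \cite{Wa} and of Friedberg and Hoffstein \cite{FH}. For $n\ge2$ it is an open problem: the first moment has not been evaluated, and the associated double Dirichlet series has an infinite group of functional equations. The same difficulty arises in the question of Hoffstein and Lee, whether one $d$ can serve for two forms on $\GL_2$ (see \cite{Sim}, which approaches this through Goldfeld's conjecture). If characters of arbitrary order are allowed, non-vanishing is known in degrees $3$ and $4$ by \cite{Luo} and \cite{RY}, and for ordinary symplectic $\pi$ with more than one critical point by \cite{DJR}. These methods do not produce quadratic characters.

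We prove the expected statement, in every even degree and simultaneously for any finite number of representations (see Theorem~\ref{main}), provided that each of them
\begin{itemize}
\item is regular algebraic,
\item is a twist of the Steinberg representation at some odd prime,
\item has an Iwahori-fixed vector at $2$.
\end{itemize}
That is, if $\pi_1,\dots,\pi_r$ are of this kind and have root number $+1$, then
$$L(\half,\pi_1\otimes\chi_d)\cdots L(\half,\pi_r\otimes\chi_d)\ne0$$
for infinitely many squarefree $d$. Nothing is assumed about ordinarity, gaps between the weights, or residual Galois representations. The method gives no useful count of the $d$, and it does not reach forms of level one.

The proof is $2$-adic. Its three parts, and the earlier work behind them, are as follows.
\begin{enumerate}
\item Finitely many irreducible symplectic $2$-adic Galois representations have a common quadratic twist for which all the Selmer groups have dimension at most $1$ (see Theorem~\ref{twist}). Arranging twists in cubes, and extrapolating Selmer classes from all vertices but one, are ideas of Smith \cite{Sm1,Sm2}. His formula for the Cassels--Tate pairing is effective only under conditions on the residual representation. We avoid these by using a quadratic refinement built from the Evens norm \cite{Ev}. The auxiliary primes are chosen in pairs, by a device of Khare, Larsen and Ramakrishna \cite{KLR}.
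\item Over an imaginary quadratic field, a central zero produces a Selmer class (see Theorem~\ref{converse}). Deforming a non-tempered form and then choosing a lattice is the method of Bella\"iche and Chenevier \cite{BC} and of Skinner and Urban \cite{SU}; see also \cite{He}. Their results for unitary groups need a gap in the weights. For root number $+1$ we remove that condition by starting from a theta lift of singular weight. For elliptic curves, converse theorems at $2$ are the subject of the recent preprints \cite{BT,OA}.
\item It remains to tell dimension $0$ from dimension $1$ (see Proposition~\ref{parity}). Here we use Nekov\'a\v r's principle \cite{Ne} that parity is unchanged by deformation.
\end{enumerate}

\section{Selmer groups of quadratic twists}

This section uses only Galois cohomology. Put $G=\Gal(\overline\Q/\Q)$. Let $L$ be a finite extension of $\Q_2$, enlarged when convenient, and $\cO$ its ring of integers. We write $V_d=V\otimes\chi_d$, and $\partial$ for the coboundary on cochains.

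\begin{definition}
A continuous, finitely ramified representation $V$ of $G$ over $L$ is {\em admissible} if
\begin{itemize}
\item it is absolutely irreducible, and de Rham at $2$,
\item it has a non-degenerate equivariant alternating form $\langle\ ,\ \rangle$ with values in $L(1)$,
\item $H^0(\Q_p,V_d)=0$ for all primes $p$ and all $d$.
\end{itemize}
\end{definition}

For such $V$, local duality and the Euler characteristic formula give $H^1(\Q_v,V_d)=0$ for $v\ne2$. The subspace $H^1_f(\Q_2,V_d)$ is its own annihilator.

\begin{theorem}\label{twist}
Let $V^{(1)},\dots,V^{(r)}$ be admissible and let $S$ be a finite set of places. There is a squarefree $d>1$, which is a square in $\Q_v$ for all $v\in S$, such that $\dim H^1_f(\Q,V^{(i)}_d)\le1$ for every $i$.
\end{theorem}

We enlarge $S$ to contain $2$, $\infty$ and the ramified primes. Below, $V$ is any one of the $V^{(i)}$ and $T$ is a fixed stable lattice in it. By Burnside's theorem there is an integer $c$, which we take to be the same for all $i$, such that the image of $\cO[G]$ contains $2^c\mathrm{End}(T)$.

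Let $\Sel(d)$ be the group of classes in $H^1(\Q,(V/T)_d)$ which lie in the image of $H^1_f(\Q_v,V_d)$ at every $v$. It is a finite direct sum of finite cyclic $\cO$-modules and copies of $L/\cO$. We say that a summand has {\em size $k$} if it is killed by $2^{3k}$ but not by $2^{k/4}$. We shall construct a family of twists in which the number of summands is bounded. We then show that if many members had Selmer dimension at least $2$, there would be many summands of each of a large number of sizes.

\subsection{Auxiliary primes}

Choose a finite Galois extension $F/\Q$, unramified outside $S$ and containing $\sqrt{-1}$, such that $G_F$ acts trivially on each $T/2^{c+2}T$. By the choice of $c$, the group $G_F$ acts trivially on $\Lambda/4\Lambda$ for every stable $\cO$-submodule $\Lambda$ of $V^2$. Put $\Delta=\Gal(F/\Q)$. Let $\mathfrak m$ be a $\Delta$-stable modulus supported on $S$ such that elements $\equiv1\bmod\mathfrak m$ are squares at all places above $S$, and let $F'$ be its ray class field. Every quadratic extension of $F$ unramified outside $S$ lies in $F'$.

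Let $\cP$ be the set of primes $q\notin S$ that split completely in $F'$, each taken with a place of $\overline\Q$ above it. Such a $q$ is a square at every place of $S$. The chosen place gives a decomposition group $D_q$, a generator $\tau_q$ of tame inertia, and a Frobenius element $\sigma_q$, which we take to fix $\sqrt q$. It also gives a prime $(\varpi_q)$ of $F$, with $\varpi_q\equiv1\bmod\mathfrak m$ of norm $q$.

Let $\kappa_a\colon G_F\to\F_2$ be the Kummer character of $a\in F^\times$, and put
$$\lambda(q,q')=\sum_{g\in\Delta}\kappa_{g\varpi_{q'}}(\sigma_q)\,g\ \in\F_2[\Delta].$$
The augmentation of $\lambda(q,q')$ is $\kappa_{q'}(\sigma_q)$, which is $0$ if $q=q'$. By quadratic reciprocity in $F$, the involution $g\mapsto g^{-1}$ takes $\lambda(q,q')$ to $\lambda(q',q)$, also when $q=q'$. The element $\lambda(q,q)$ is a spin in the sense of \cite{FIMR}, and Chebotarev's theorem gives no control over it. This is why we use pairs of primes.

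Fix $q_0\in\cP$. A {\em block} is a pair $(q,q')$ of further distinct primes in $\cP$ with
$$\lambda(q,q)=\lambda(q,q')=\lambda(q',q)=\lambda(q',q'),\qquad\lambda(q,q_0)=\lambda(q',q_0)=1.$$
We call $q$ and $q'$ {\em unlinked} if $\lambda(q,q')=0$. A {\em grid} is a product $X=X_1\times\dots\times X_N$ of finite sets of blocks, in which no prime is used twice and primes from different $X_i$ are unlinked. For $x\in X$ let $d(x)$ be the product of $q_0$ and the $2N$ primes of $x$. We write $\chi_x$, $V_x$, $\Sel(x)$ for the objects attached to $d(x)$.

\begin{lemma}\label{blocks}
Let $\cR\subset\cP$ be a finite set containing $q_0$. Let $E_0$ be generated over $F'$ by the $\sqrt{g\varpi_q}$ with $g\in\Delta$ and $q\in\cR$. Let $E\supset E_0$ be finite and Galois over $\Q$, and let $H$ be a subgroup of $\Gal(E/E_0)$. Then there are $\gamma\in\Gal(E/\Q)$ and a subset $H'\subset H$, with $|H'|\ge2^{-|\Delta|}|H|$, having the following property. For each $h\in H'$ there are infinitely many disjoint blocks $(q,q')$, unlinked from $\cR\setminus\{q_0\}$, with $\sigma_q|_E=\gamma$ and $\sigma_{q'}|_E=\gamma h$.
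\end{lemma}

\begin{proof}
The square roots are independent over $F'$, since each is ramified at its own prime. Let $\gamma\in\Gal(E/F')$ negate $\sqrt{\varpi_{q_0}}$ and fix the others. A prime with Frobenius in $\gamma H$ lies in $\cP$ and has the required linking with $\cR$.

For each $h\in H$, the spin is constant on some set $\cP_h$ of primes of $F$ with Frobenius $\gamma h$ that has positive upper density. One value $s$ of the spin occurs in this way for a set $H'$ of at least $2^{-|\Delta|}|H|$ elements $h$. After translating $\gamma$ we may assume $1\in H'$.

Let $h\in H'$, and take $q_1,\dots,q_j\in\cP_1$ of distinct residue characteristics. The primes $q'$ of $F$ with $\lambda(q',q_i)\ne s$ for all $i$ have density $(1-2^{-|\Delta|})^j$. So for large $j$ there are $q'\in\cP_h$ and $i$ with $\lambda(q',q_i)=s$. As $s$ is fixed by the involution, $(q_i,q')$ is a block. Any finite set of primes can be avoided in this construction.
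\end{proof}

\begin{lemma}\label{silent}
Let $x$ be a point of a grid, and $u$ a $1$-cocycle of $G$ with values in a finite $\F_2[\Delta]$-module. Suppose that $u$ vanishes on inertia at primes outside $S$ not dividing $d(x)$, and on $D_q\cap\ker\chi_x$ for each $q\mid d(x)$. Then $a_q=u(\tau_q)$ is the same for all $q\mid d(x)$.
\end{lemma}

\begin{proof}
On $G_F$ the homomorphism $u-\sum_{q,g}\kappa_{g\varpi_q}\cdot ga_q$ is unramified outside $S$, so it factors through $\Gal(F'/F)$. Hence for a block $(q,q')$ of $x$ with spin $s$ we have
$$u(\sigma_q)=u(\sigma_{q'})=a_{q_0}+s(a_q+a_{q'}).$$
Taking augmentations of the $\lambda$'s shows that $\chi_x(\sigma_q)=-1$. So $u(\sigma_q\tau_q)=0$, that is, $u(\sigma_q)=a_q$. The same holds for $q'$. Therefore $a_q=a_{q'}$, and then $a_q=a_{q_0}$.
\end{proof}

A cocycle $u$ with values in $V_x^2$ defines an affine action $g*v=gv+u(g)$. For $q\mid d(x)$, the element $\tau_q$ acts as the reflection in the point $P_q=u(\tau_q)/2$. This point is fixed by $D_q$, because inertia is normal in $D_q$.

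\begin{lemma}\label{lattice}
Let $x$ be a point of a grid.

(a) The number of summands of $\Sel(x)$ is at most a constant $r_0$, independent of $x$ and of the grid.

(b) Suppose $\dim H^1_f(\Q,V_x)\ge2$. Then there are a stable lattice $\Lambda$ with $2^cT^2\subset\Lambda\subset T^2$, and a cocycle $u_x\colon G\to\Lambda_x$ with class in $H^1_f(\Q,V_x)^2$, such that for each $q\mid d(x)$ the point $P_q$ lies in $\Lambda$ and the vectors $g*P_q-P_q$ span $\Lambda$.
\end{lemma}

\begin{proof}
(a) A class in $\Sel(x)[2]$ is represented by a cocycle with values in $(V/T)[2]$. On $D_q$, for $q\mid d(x)$, it is the coboundary of an element killed by $4$. So Lemma~\ref{silent} applies. The cocycles which vanish at $\tau_{q_0}$ are therefore unramified outside $S$, and they have bounded index.

(b) Every class in $H^1_f(\Q,V_x)$ has a unique representative vanishing at $\tau_{q_0}$. Take two such cocycles with values in $T$ that are independent modulo the maximal ideal of $\cO$. Let $u_x$ be the pair, and $\Lambda$ the span of its values. Then $\Lambda$ is stable and $\mathrm{End}(T)\Lambda=T^2$, so $\Lambda\supset2^cT^2$.

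For $q\mid d(x)$ let $\Lambda_q$ be the span of the values of the cocycle $g\mapsto g*P_q-P_q$. Thus $\Lambda_{q_0}=\Lambda$. On $D_{q'}$ this cocycle is $g\mapsto(g-1)(P_q-P_{q'})$. In particular $2(P_{q'}-P_q)\in\Lambda_q$, and the reduction of the cocycle modulo $2\Lambda_q$ satisfies the hypotheses of Lemma~\ref{silent}. It vanishes at $\tau_q$, hence at $\tau_{q'}$, so $P_{q'}-P_q\in\Lambda_q$. It follows that all the $\Lambda_q$ are equal, and since $P_{q_0}=0$ they contain all the $P_q$.
\end{proof}

\subsection{Cubes}

Let $Y\subset X$ be the set of $y$ with $\dim H^1_f(\Q,V_y)\ge2$, and choose $\Lambda$ and $u_y$ for each $y\in Y$. Let $k$ be a multiple of $4$ with $4c+16\le k\le N$. The {\em colour} of $y\in Y$ consists of $\Lambda$ and the following data modulo $2^{2k+1}\Lambda$:
\begin{itemize}
\item the values of $u_y$ on a fixed set of representatives for $\Gal(F'/\Q)$,
\item the restrictions of $u_y$ to fixed decomposition groups $D_v$, $v\in S$,
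\item the ordered list of the $2N+1$ values $u_y(\tau_q)$, $q\mid d(y)$.
\end{itemize}
The number of colours is bounded independently of the sizes of the $X_i$.

We freeze the first $N-k$ coordinates and renumber the remaining factors as $X_1,\dots,X_k$. Let $S'$ consist of $S$, $q_0$ and the frozen primes. Two points $x,z$ with $x_i\ne z_i$ for all $i$ span a cube, whose vertices are the $y$ with $y_i\in\{x_i,z_i\}$. The characters $\chi_y$ of the vertices agree on $D_v$ for $v\in S'$. We say that $x$ {\em covers} $z$ if all the vertices other than $z$ lie in $Y$ and have the same colour. No condition is put on $z$ itself.

Suppose that $x$ covers $z$. Identify the cube with $\F_2^k$, with $z$ as origin, and let $R$ be the ring of $\cO$-valued functions on it spanned by the characters. It contains $2^k$ times any function, and twice the indicator function of any facet. A function supported at $z$ lies in $R$ exactly when its value is divisible by $2^k$. The submodule $\Lambda\otimes R$ of $\prod_y\Lambda_y$ is stable under $G$. So is
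$$\cW=\Lambda\otimes R+2^{k/2+2}\Lambda_z,$$
where the second term is supported at $z$.

\begin{lemma}\label{extrapolate}
(a) The cocycle $(u_y)_{y\ne z}$ takes values in the projection of $\Lambda\otimes R$.

(b) Suppose that $\Sel(z)$ has no summand of size $k$. Then there is a cocycle $u_z\colon G\to\Lambda_z/2^{2k+1}$ such that $(u_y)_y$ takes values in the image of $\Lambda\otimes R+2^{k/2+3}\Lambda_z$. At every place $v$, the restriction of $u_z$ lifts to a $\Lambda_z$-valued cocycle with class in $H^1_f(\Q_v,V_z)^2$.
\end{lemma}

\begin{proof}
(a) Push the cocycle into the finite quotient of $\prod_{y\ne z}\Lambda_y$ by that projection. By the equality of colours, it vanishes there on the representatives for $\Gal(F'/\Q)$. It also vanishes on inertia outside $S$. Indeed, modulo $2^{2k}$ its value at $\tau_q$ is $2P_q$ times the indicator function of a facet or of the whole cube, and $P_q\in\Lambda$.

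If it were not zero, the module spanned by its values would have a simple quotient. That quotient is an $\F_2[\Delta]$-module, so the cocycle with values in it factors through $\Gal(F'/\Q)$. It is therefore zero, a contradiction.

(b) By (a) there is a unique cocycle $u'\colon G\to\Lambda_z/2^k$ completing $(u_y)_{y\ne z}$ to a function with values in $\Lambda\otimes R$. It agrees with $u_x$ on $D_v$ for $v\in S'$, and it vanishes on inertia at the primes outside $S$ not dividing $d(z)$. For $q\mid d(z)$ the group $H^1(\Q_q,(V/T)_z)$ is killed by $2$. Hence $[2^{1-k}u']\in\Sel(z)^2$.

Put $k'=3k/4-1$. Multiplication by $2^{k/4}$ kills the small summands of $\Sel(z)$, and the $2^{3k}$-torsion of the others is free over $\cO/2^{3k}$. So $[2^{-k'}u']=[2^{-k'}u_z]$ for some cocycle $u_z\colon G\to T_z^2/2^{3k}$ with $[2^{-3k}u_z]\in\Sel(z)^2$. Changing $u_z$ by a $T^2$-valued coboundary of an element of $V^2$, we may assume $u_z\equiv u'\bmod2^{k'}T^2$. Now $2^{k'}T^2\subset2^{k/2+3}\Lambda$ and $2^{3k}T^2\subset2^{2k+1}\Lambda$. The local lifts exist by the definition of $\Sel(z)$.
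\end{proof}

\subsection{A reciprocity law}

We continue to assume that $x$ covers $z$, and we put $z'=(z_1,\dots,z_{k-1})$. Our aim is to show that the existence of $u_z$ imposes a Frobenius condition on the last block $z_k$.

Let $B$ be the symmetric form $\langle v_1,v_2'\rangle+\langle v_1',v_2\rangle$ on $V^2$, scaled so that $B(\Lambda,\Lambda)=\cO(1)$. Let $M$ be the analogue of $\Lambda\otimes R$ for the face $y_{k-1}=z_{k-1}$, $y_k=z_k$. Let $J\subset M\otimes L$ be the module of functions supported at $z$ with value in $2^{k/2}\Lambda$. On $M\otimes L$ define equivariant forms
$$b(m,m')=2^{2-k}\sum_y\pm B(m(y),m'(y)),\qquad Q(m)=\half b(m,m),$$
with the sign $+$ exactly when $y_1=z_1$. This sign is a non-trivial character of the face. So if $m$ is expanded in characters, $b(m,m)$ pairs each coefficient with a different one, and every term occurs twice. Thus
\begin{equation}\label{even}
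Q(M)\subset\cO(1),\qquad b(J,J)\subset4\cO(1),\qquad2^{k/2}J\subset M.
\end{equation}

Let $(-1)^s$ and $(-1)^t$ be the characters by which $\chi_y$ changes when we switch $y_{k-1}$ and $y_k$ respectively. Let $C=\{1,\alpha,\beta,\alpha\beta\}$ be a four-group, and map $G$ to $C$ by $g\mapsto\alpha^{s(g)}\beta^{t(g)}$. The four characters of $C$ identify $M\otimes\Z[C]$ with $\Lambda\otimes R$. They identify $\cW$ with the set of $W=\sum_{a\in C}W_a\otimes a$ such that $W_1\in M+J$ and all $W_a-W_1\in M$.

Let $X_a$ be the coordinate forms on $\Z[C]$. Their differences span a $C$-lattice $I$ with basis
$$e=X_\alpha-X_1,\qquad f=X_\beta-X_1,\qquad f'=X_{\alpha\beta}-X_\alpha.$$
The element $\alpha$ sends $(e,f,f')$ to $(-e,f',f)$, and $\beta$ sends it to $(e+f'-f,-f,-f')$. For $i\in I$ and $W\in\cW$ we have $iW\in M$.

We first work on the group $\Gamma=\cW\rtimes G$, and write $W$ for its tautological cocycle. Let $I^{(2)}\subset I\otimes I$ be the symmetric tensors. Define a $2$-cocycle $\cB$ with values in $\mathrm{Hom}(I\otimes I,\cO(1))$ and a $1$-cochain $\cQ$ with values in $\mathrm{Hom}(I^{(2)},\cO(1))$ by
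$$\cB(g,g')(i\otimes i')=b\bigl(iW(g),\,i'(gW(g'))\bigr),\qquad\cQ(g)(i\otimes i)=Q(iW(g)).$$
Then $\partial\cQ=-\cB$ on $I^{(2)}$. Put $\nu=f\otimes f'$. Modulo $2$ the cochain $\partial\nu$ takes symmetric values, so $\fn=\nu\cup\cB+\partial\nu\cup\cQ$ is a $2$-cocycle with values in $\cO/2$. This is the Evens norm. Explicitly,
$$\fn(g,g')=b\bigl(fW(g),\,f'(gW(g'))\bigr)+s(g)\,b\bigl(fW(g'),f'W(g')\bigr).$$
It is inflated from the finite group $\Gamma_0=(M/2)^2\rtimes\overline G$, to which $\Gamma$ maps by means of $(fW,f'W)$. Here $\overline G$ is the quotient of $G$ that records $s$ and the action on $M/2$.

Let $\widetilde\Gamma_0$ be the central extension of $\Gamma_0$ by $\cO/2$ defined by $\fn$, and let $\zeta$ be its central coordinate, so that $\partial\zeta=\fn$. Put $\widetilde\Gamma=\Gamma\times_{\Gamma_0}\widetilde\Gamma_0$.

Finally put $\Sigma=2e+f+f'$ and $\theta=\Sigma-2f$. Write the cochain $w=X_1W$ as $w_0+w'$, with $w_0$ valued in $M$ and $w'$ in $J$. We take $w'$ to be a function of $w\bmod M$ which is zero when $w\in M$.

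\begin{lemma}\label{cochain}
There is a function $\xi\colon C\to I^{(2)}/4$, with
$$\xi(1)=0,\qquad\xi(\alpha)=2e\otimes e,\qquad\xi(\beta)=-(f\otimes\theta+\theta\otimes f),$$
such that
$$\eta=b(w\cup\Sigma W)+4b(w'\cup w_0)+(e\otimes f)\cup\cB-\xi\cup\cQ+2t\cup\zeta$$
is a $2$-cocycle on $\widetilde\Gamma$ with values in $(L/4\cO)(1)$. It depends on $W$ only modulo $2^{2k}\prod_y\Lambda_y$.
\end{lemma}

\begin{proof}
Let $\delta=\partial X_1$, a cocycle with values in $I$. Then $\partial w=\delta\cup W$ has values in $M$, and so does $\partial w'$. Since $\Sigma=\sum_aX_a-4X_1$, we have $\partial(\Sigma W)=-4\partial w$. The coboundary of the first two terms of $\eta$ is therefore
$$b(\partial w\cup\Sigma W)+4b(w\cup\partial w)+4b(\partial w'\cup w_0)-4b(w'\cup\partial w_0).$$
Modulo $4$ the last three terms add up to $4b(w'\cup\partial w')$, which is $0$ by (\ref{even}). As $\Sigma$ is invariant modulo $4$, what remains is $(\delta\otimes\Sigma)\cup\cB$. So the first three terms of $\eta$ have coboundary $\omega\cup\cB$, where $\omega=\delta\otimes\Sigma+\partial(e\otimes f)$ is a $1$-cocycle of $C$ modulo $4$. One computes
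$$\omega(\alpha)=2e\otimes e,\qquad\omega(\beta)=f\otimes\theta-\theta\otimes f+2f\otimes f.$$

Put $\xi=\omega-2t\cup\nu$. It has the stated values, and $\xi(\alpha\beta)=\xi(\alpha)+\alpha\xi(\beta)$ is also symmetric. We have $\partial\xi=2t\cup\partial\nu$, so
$$\partial(\xi\cup\cQ)=2t\cup\partial\nu\cup\cQ+\xi\cup\cB=\omega\cup\cB+2t\cup\fn\pmod4.$$
Hence $\partial\eta=0$. A change of $W$ by $2^{2k}\prod_y\Lambda_y$ changes each $W_a$ by an element of $2^kM$, and by (\ref{even}) this does not affect $\eta$.
\end{proof}

On the two halves of the facet $y_k=x_k$, the components of $W$ are $-(f+f')W$ and $-(f-f')W$. So by Lemma~\ref{extrapolate}(a) the cocycles $u_y$ on that facet define a homomorphism $\phi\colon G\to\Gamma_0$. Both $\widetilde\Gamma_0$ and $\phi$ depend only on $x$ and $z'$.

For a prime $q$ of one of the blocks $x_i$ or $z_i$, the point $P_q$ is determined modulo $2^{2k}$ by the colour and by the position of $q$. Let $p_q\in\Gamma_0$ be the image of the constant function $P_q\in\cW$. It acts on $\widetilde\Gamma_0$ by conjugation.

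\begin{prop}\label{reciprocity}
The map $\phi$ has a lift $\tilde\phi\colon G\to\widetilde\Gamma_0$ that is unramified outside $S'$ and the primes of the $x_i$ and $z_i$ with $i<k$. For any such lift, if $\Sel(z)$ has no summand of size $k$, then
\begin{equation}\label{sum}
\sum_{q\in x_k\cup z_k}\zeta\bigl(p_q^{-1}\tilde\phi(\sigma_q)p_q\bigr)=0 .
\end{equation}
\end{prop}

\begin{proof}
We shall use the following remark. Let $q$ be odd, and let $\psi$ be a normalised $2$-cocycle of $D_q$ with values in $A(1)$, for a $2$-primary group $A$. Suppose that $\psi$ is inflated from the quotient $\Z/2\times\widehat\Z$ generated by $\tau_q$ and $\sigma_q$, and that $\psi(\tau_q,\tau_q)=0$. In the extension defined by $\psi$, the element $\tau_q$ has a lift of order $2$. The extension is determined by the commutator of this lift with a lift of $\sigma_q$. Comparison with the Hilbert symbol gives
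\begin{equation}\label{inv}
\mathrm{inv}_q\,\psi=\psi(\tau_q,\sigma_q)-\psi(\sigma_q,\tau_q)\in A[2].
\end{equation}

{\em Existence of the lift.} On $D_v$ with $v\in S'$ we have $s=t=0$ and $f'W\equiv0$, so $\phi^*\fn=0$. Now let $q$ belong to $x_i$ or $z_i$. After conjugation by $p_q$, both $fW$ and $f'W$ vanish at $\tau_q$ modulo $2$. By (\ref{inv}) the invariant of $\phi^*\fn$ is $s(\tau_q)\,b(fW(\sigma_q),f'W(\sigma_q))$. If $s(\tau_q)=1$, then $\tau_q$ acts on $(M/2)^2$ by exchanging the factors. It commutes with $\sigma_q$, so the two arguments of $b$ agree modulo $2$, and the invariant is $0$ by (\ref{even}).

At all other places $\phi$ is unramified. So $\phi^*\fn$ is locally trivial, hence trivial, and a lift exists. Twisting by quadratic Dirichlet characters, we make it unramified at every odd prime where $\phi$ is. This includes the primes of $z_k$. It also includes those of $x_k$, because $u_y(\tau_q)=2P_q$.

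{\em The relation.} Together with $\tilde\phi$, the cocycles $u_y$ of Lemma~\ref{extrapolate}(b) pull $\eta$ back to a $2$-cocycle of $G$. The sum of its local invariants is zero. To compute the invariant at $v$ we may replace $u_z$ by its local lift, which gives a homomorphism $D_v\to\widetilde\Gamma$. We may also conjugate that homomorphism in $\widetilde\Gamma$. Outside $S'$ and the blocks everything is unramified, and the invariant is $0$.

Let $v\in S'$. Then $D_v$ maps trivially to $C$, and we may replace every $u_y$ with $y\ne z$ by $u_x$. So $W=m\otimes1+j\otimes\sum_aa$, where $m$ is the constant function $u_x$ and $j$ is the $J$-valued cocycle $(u_z-u_x)/4$. Here $w=m+j$, $eW=fW=-m$ and $\Sigma W=-3m$. Also $w'-j$ has values in $M\cap J$, and $b(m\cup m)=0$ because the signs in $b$ sum to zero. Substituting, we find
$$\eta=b(j\cup m)=2^{-k}B\bigl((u_z-u_x)\cup u_x\bigr).$$
This has invariant $0$, since $H^1_f(\Q_v,V_z)$ is isotropic.

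Let $q$ belong to $x_i$ or $z_i$. Consider the function on the cube whose value at a vertex $y$ with $q\mid d(y)$ is the fixed point of $\tau_q$ for $u_y$, and whose value at the other vertices is $P_q$. By Lemma~\ref{extrapolate}(b) it lies in $\cW$, and it maps to $p_q$. Conjugating by it, we arrange that $W(\tau_q)=0$. Then $U=W(\sigma_q)$ is fixed by $\tau_q$.

The first three terms of $\eta$ now vanish whenever an argument is $\tau_q$. If $i<k$, then $t$ vanishes on $D_q$, as $q$ is unlinked from $X_k$. If $i=k$, then $\zeta(\tau_q)=0$. So (\ref{inv}) gives
$$\mathrm{inv}_q\,\eta=-\cQ(\sigma_q)(\xi(\tau_q))+2t(\tau_q)\,\zeta\bigl(p_q^{-1}\tilde\phi(\sigma_q)p_q\bigr).$$
The first term is zero in each of the three possible cases.
\begin{itemize}
\item If $i<k-1$, then $\tau_q$ maps to $1\in C$.
\item If $i=k-1$, then $\tau_q$ maps to $\alpha$ and acts on $M$ by $\pm1$. So $eU$ is $0$ or $-2U_1$, and lies in $2M+(M\cap J)$. By (\ref{even}), $2Q(eU)\equiv0\bmod4$.
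\item If $i=k$, then $\tau_q$ maps to $\beta$ and acts on $M$ by $\pm1$. So $fU=0$ or $\theta U=0$, since $\theta=X_\alpha+X_{\alpha\beta}-X_1-X_\beta$.
\end{itemize}
The sum of the invariants is thus twice the left side of (\ref{sum}), in $\cO/4$.
\end{proof}

\subsection{Counting}

We now construct the grid, given $N$ and an integer $m$. Applying Lemma~\ref{blocks} with $H=1$, choose the first $N-1$ factors with $m$ blocks each. Let $\cR$ consist of $q_0$ and the primes used so far. The orders of the groups $\widetilde\Gamma_0$ are bounded in terms of $N$ and the $V^{(i)}$. Let $E$ be the compositum of $E_0$ and all Galois extensions of $\Q$ that are unramified outside $S\cup\cR$ and have degree within this bound. Every $\tilde\phi$ factors through the finite group $\Gal(E/\Q)$.

Let $\cN\subset G$ be the closed normal subgroup generated by inertia at $\cR$. Put $\cN'=[\cN,G]$, and let $H$ be the image of $[\cN',\cN']$ in $\Gal(E/\Q)$. It fixes $E_0$, which is abelian over $F$. For the last factor of the grid take $m$ blocks for each $h\in H'$, as in Lemma~\ref{blocks}. We write $h(z_k)$ for the element attached to a block $z_k$.

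Fix one lift $\tilde\phi$ for each pair $(x,z')$ that occurs. Inertia at $\cR$ is central in $\overline G$, so $\phi(\cN')\subset(M/2)^2$. Hence $\tilde\phi$ restricts to a homomorphism $\psi_{x,z'}$ from $H$ to the central subgroup $\cO/2$. The left side of (\ref{sum}) is therefore $\Psi_{x,z'}(h(z_k))$, where $\Psi_{x,z'}$ is $\psi_{x,z'}$ plus a constant depending only on $x$ and $z'$.

\begin{lemma}\label{independent}
There is an $h_{x,z'}\in H$ with $\psi_{x,z'}(h_{x,z'})\ne0$ which lies, for every $i<k$, in the normal closure of inertia at a prime of $z_i$.
\end{lemma}

\begin{proof}
Let $\tau_i$ generate tame inertia at a prime of $z_i$, and let $P_i$ be its fixed point at the vertex $y=(z',x_k)$. For $g_1,g_2\in G$ put
$$h_1=[\tau_1,g_1],\qquad h_2=[\tau_{k-1},[\dots,[\tau_2,g_2]\dots]].$$
These lie in $\cN'$. At $y$ they act as the translations by $2(P_1-g_1*P_1)$ and $\pm2^{k-2}(P_2-g_2*P_2)$. At every other vertex of the facet $y_k=x_k$, one of them acts trivially. Therefore
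\begin{align*}
\psi_{x,z'}([h_1,h_2])&=b(fW(h_1),f'W(h_2))+b(f'W(h_1),fW(h_2))\\
&=2^{1-k}\sum_{y_k=x_k}\pm B(u_y(h_1),u_y(h_2))\\
&=B(P_1-g_1*P_1,\,P_2-g_2*P_2)\pmod2.
\end{align*}
By Lemma~\ref{lattice}(b) this is a unit for suitable $g_1$ and $g_2$.
\end{proof}

\begin{prop}\label{count}
Fix $N$, $k$ and $\epsilon>0$. If $m$ is large, then the proportion of $z\in X$ for which $\Sel(z)$ has a summand of size $k$ is at least $\half|Y|/|X|-3\epsilon$.
\end{prop}

\begin{proof}
It is enough to prove this with the first $N-k$ coordinates frozen. Let $c_1$ bound the number of colours.

A subset of $Y$ of density at least $\epsilon$ in $X$ contains a monochromatic set of density at least $\epsilon/c_1$. By $k$ applications of the Cauchy--Schwarz inequality, at least a proportion $(\epsilon/c_1)^{2^k}$ of the pairs $(x,z)$ have all their vertices in that set. For large $m$ few pairs share a coordinate. So some $x$ covers at least $\half(\epsilon/c_1)^{2^k}|X|$ points of the set. Repeating this, we find points $x^1,\dots,x^{m_0}$, with $m_0$ bounded independently of $m$, that cover all but $\epsilon|X|$ points of $Y$.

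Call $z$, $z'$ or $z_k$ {\em generic} if it shares no coordinate with any $x^j$. For large $m$ the covered generic points have density at least $|Y|/|X|-2\epsilon$. For generic $z$ let $j(z)$ be the least $j$ such that $x^j$ covers $z$, if there is one. As the generic block $z_k$ varies, the partial function $z'\mapsto j(z',z_k)$ is determined by the membership in $Y$, and the colours, of the points $(y',z_k)$ with $y'$ not generic. So at most $(c_1+1)^{km_0m^{k-2}}$ partial functions occur.

Fix one of them, with domain $Z$. Abbreviate $\Psi_{x^{j(z')},z'}$ to $\Psi_{z'}$, and do the same for $\psi$ and for the elements of Lemma~\ref{independent}. If $z'\ne z''$ lie in $Z$, then some block of $z'$ occurs neither in $z''$ nor in any $x^j$. The lift $\tilde\phi$ for $z''$ is unramified at that block, so $\psi_{z''}(h_{z'})=0$.

Take $h$ uniformly at random in $H$, and multiply it by each $h_{z'}$ independently with probability $\half$. The product is again uniform. Given $h$, the events that $\Psi_{z'}$ is non-zero on the product are independent, and each has probability at least $\half$. By Hoeffding's inequality,
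\begin{equation}\label{many}
\#\{z'\in Z:\Psi_{z'}(h)\ne0\}\ge\half|Z|-\epsilon m^{k-1}
\end{equation}
for all but a proportion $\exp(-2\epsilon^2m^{k-1})$ of the $h\in H$.

Now sum over the partial functions, and recall that $|H'|\ge2^{-|\Delta|}|H|$. For large $m$, all but a proportion $\epsilon$ of the blocks $z_k$ satisfy (\ref{many}) with $h=h(z_k)$, for every partial function at once. Proposition~\ref{reciprocity} now gives the result.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{twist}.}
Let $k$ run through $16^i(4c+16)$ for $1\le i\le l$, and let $N$ be the largest of these values. No summand has two of these sizes. So Lemma~\ref{lattice}(a) and Proposition~\ref{count} give
$$l\left(\half|Y|/|X|-3\epsilon\right)\le r_0$$
for large $m$. Taking $l$ large and $\epsilon$ small, we get $|Y|<|X|/r$ for each of the $r$ representations, on one and the same grid. Some $x$ lies in none of the sets $Y$, and we take $d=d(x)$. \hfill$\square$

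\section{Central zeros and Selmer classes}

In this section $K$ is an imaginary quadratic field in which $2=\fp\bar\fp$ splits. We fix an isomorphism $\C\cong\overline\Q_2$. Our conventions give $L(1)$ the Hodge--Tate weight $-1$ and the crystalline Frobenius eigenvalue $\half$.

Call an automorphic representation $\Pi$ of $\GL_r(\A_K)$, with $r$ even, {\em regular} if it is an isobaric sum of conjugate self-dual cuspidal representations and its archimedean parameter is $\bigoplus(z/\bar z)^{\lambda_i}$ with distinct $\lambda_i\in\half+\Z$. By \cite{CH,Ca} there is then a semisimple representation $\rho_\Pi$ of $G_K$ that corresponds to $\Pi|\cdot|^{1/2}$ at every finite place, monodromy included. It is de Rham with distinct weights, and pure of weight $-1$ at every finite place. Its conjugate under $\Gal(K/\Q)$ is $\rho_\Pi^*(1)$. We write $\epsilon(\Pi)$ for the root number.

\begin{definition}
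We say that $\Pi$ on $\GL_{2n}(\A_K)$ satisfies the {\em standing hypotheses} if
\begin{itemize}
\item it is regular, and $\Pi_\fp$ has an Iwahori-fixed vector,
\item it is a twist of the Steinberg representation at a place above an odd prime $\ell$,
\item either $n$ is even or $\ell$ does not split in $K$.
\end{itemize}
\end{definition}

The second condition makes $\Pi$ cuspidal and $\rho_\Pi$ absolutely irreducible. The section is devoted to the following result.

\begin{theorem}\label{converse}
Let $\Pi$ satisfy the standing hypotheses, and suppose that $L(\half,\Pi)=0$. If $\epsilon(\Pi)=-1$, suppose also that no $\lambda_i$ is $\pm\half$. Then $H^1_f(K,\rho_\Pi)\ne0$.
\end{theorem}

\subsection{Limits of cusp forms}

We quote three results. The first is part of the endoscopic classification \cite{Mok,KMSW}, whose remaining inputs are supplied by \cite{AGIKMS,HD}.

\begin{fact}\label{classification}
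(a) A cuspidal regular $\Pi$ descends, compatibly with all local parameters, to any unitary group for $K/\Q$ of the same rank that is quasi-split at each finite place where $\Pi$ is not square-integrable.

(b) Let a cuspidal representation of a unitary group of even rank be a discrete series at infinity, with sufficiently regular infinitesimal character. Then it is tempered everywhere, and its local parameters are those of a regular $\Pi$.
\end{fact}

There is a definite Hermitian space of dimension $2n$ whose group is quasi-split at all primes if $n$ is even, and at all but any one given non-split prime if $n$ is odd. So under the standing hypotheses $\Pi$ descends to a representation $\sigma$ of a definite unitary group.

At $2$ our unitary groups are $\GL_r(\Q_2)$. The characters in the Jacquet module of an Iwahori-spherical representation give certain orderings $(\varphi_1,\dots,\varphi_r)$ of the Frobenius eigenvalues of its parameter twisted by $|\cdot|^{1/2}$. We call these its {\em refinements}; they are the accessible refinements of \cite[\S6.4]{BC}. The Steinberg representation of $\GL_2$ has the refinement $(\half,1)$, and the trivial representation has $(1,\half)$. The refinements of an induced representation are the shuffles of those of its factors.

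We index the weights of holomorphic cusp forms by $k\in\Z^r$, with the affine normalisation for which a holomorphic discrete series has Hodge--Tate weights $k_1<\dots<k_r$ at $\fp$. For other holomorphic forms the $k_i$ need not be increasing. The normalised $U$-operators at $2$ record the numbers $2^{-k_i}\varphi_i$.

\begin{fact}\label{families}
(\cite[\S6]{BP}, extending \cite{AIP}; \cite{Ch} for definite groups.) Fix a neat tame level and a weight $k$, not necessarily cohomological. Over some affinoid neighbourhood of $k$ in the $r$-dimensional weight space there is a finite projective module, with commuting actions of the tame Hecke algebra and of invertible normalised $U$-operators, such that
\begin{itemize}
\item its fibre at $k$ contains the holomorphic cusp forms of weight $k$ and Iwahori level at $2$,
\item its fibre at an integral weight $k'$, with all $k'_{i+1}-k'_i$ large, consists of holomorphic cusp forms of weight $k'$ and the same level.
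\end{itemize}
\end{fact}

This is the module of overconvergent cusp forms of bounded slope. It is projective because the higher cuspidal cohomology vanishes.

\begin{fact}\label{periods}
(\cite[\S5]{Ki}; it also follows from the perfectness of $(\varphi,\Gamma)$-cohomology in families \cite{KPX}.) Let $U_j\to U$ be a convergent sequence of representations $G_{\Q_2}\to\GL_r(\cO)$, and let $a_j\to a$ in $L^\times$. If $\mathrm{Fil}^0\Dc(U_j)$ contains a Frobenius eigenvector with eigenvalue $a_j$ for every $j$, then $\mathrm{Fil}^0\Dc(U)$ contains one with eigenvalue $a$.
\end{fact}

Consider a sequence of $r$-dimensional representations of $G_K$ over $L$, unramified outside a fixed finite set. Choose stable lattices and bases. By Hermite's theorem the resulting maps to $\GL_r(\cO)$ factor through one topologically finitely generated group, so a subsequence converges uniformly. We call any representation obtained in this way a {\em limit} of the sequence.

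\begin{lemma}\label{approximate}
Let $\Theta$ be a holomorphic cuspidal representation of a unitary group of even rank $r$, with weight $k$ and a refinement $\varphi$. Let $\rho_\infty$ be a semisimple representation of $G_K$ which corresponds, at each finite place not above $2$, to the parameter of $\Theta$ twisted by $|\cdot|^{1/2}$. Let $k^{(j)}\in\Z^r$ tend to $k$ $2$-adically, with $k^{(j)}_{i+1}-k^{(j)}_i\to+\infty$ for all $i$.

After passing to a subsequence, there are regular $\Pi_j$, unramified at $2$ and outside a fixed finite set, such that the $\rho_j=\rho_{\Pi_j}$ are defined over one field $L$ and
\begin{enumerate}
\item every limit of the $\rho_j$ has semisimplification $\rho_\infty$,
\item $\rho_j$ is crystalline at $\fp$, with weights $k^{(j)}_i$ and Frobenius eigenvalues $\varphi^{(j)}_i$ such that $2^{-k_i^{(j)}}\varphi_i^{(j)}\to2^{-k_i}\varphi_i$,
\item at each place not above $2$, the monodromy operators of $\rho_j$, of $\rho_\infty$ and of every limit have the same Jordan type.
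\end{enumerate}
\end{lemma}

\begin{proof}
We pass to subsequences freely. The fibres at the $k^{(j)}$ in Fact~\ref{families} have bounded dimension, and $\Q_2$ has finitely many extensions of bounded degree. So over one field $L$ they have composition series with absolutely irreducible quotients. By compactness these flags converge to a stable flag in the fibre at $k$. One of its graded pieces has the Hecke module of $(\Theta,\varphi)$ as a constituent. The corresponding pieces at $k^{(j)}$ belong to refined cuspidal representations $(\Theta_j,\varphi^{(j)})$.

Fact~\ref{classification}(b) gives $\Pi_j$. It is unramified at $2$, because the valuations of the $\varphi_i^{(j)}$ are far apart. Convergence of the Hecke eigenvalues gives (1) and (2).

For (3), fix an odd prime $p$. The tempered representation $\Theta_{j,p}$ is a constituent of $\Ind(\delta\otimes\mu_j)$, with $\delta$ a discrete series of a Levi subgroup and $\mu_j$ an unramified character. Since the level is fixed, we may take $\delta$ independent of $j$ \cite[VIII.1.2]{Wa2}. The characters of the Bernstein centre on the $\Theta_{j,p}$ converge $2$-adically, and the map from unramified characters to the Bernstein variety is finite. So we may assume $\mu_j\to\mu$ $2$-adically. Passing to the limit in the traces of the Hecke algebra shows that $\Theta_p$ is a constituent of $\Ind(\delta\otimes\mu)$. The Langlands exponent of $\Theta_p$ therefore has length at most that of $\mathrm{Re}\,\mu$ \cite[XI.2.13]{BW}.

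Write a parameter as $\bigoplus\psi|\cdot|^x\otimes S_a$, with $\psi$ bounded, $x$ real and $S_a$ the $a$-dimensional representation of $\mathrm{SL}_2$. The sum of the squares of the real exponents of the underlying representation of the Weil group is
$$\sum\dim\psi\cdot ax^2+\sum\dim\psi\cdot\frac{a^3-a}{12}.$$
The first sum is the squared length of the Langlands exponent. The second depends only on the Jordan type of the monodromy operator $N$. Call it $h(N)$. It increases strictly along the closure order of nilpotent orbits.

By (1), the parameters of $(\delta,\mu)$ and of $\Theta_p$ have the same underlying representation of the Weil group. The first has the same Jordan type as $\rho_j$. Hence $h(N_{\rho_j})\le h(N_{\rho_\infty})$. On the other hand, for a limit $U$, the operator $N_U$ lies in the closure of the orbit of $N_{\rho_j}$, and $N_{\rho_\infty}$ lies in the closure of the orbit of $N_U$. So the three orbits coincide.
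\end{proof}

\subsection{Theta lifts}

We lift from the definite group of rank $2n$ to unitary groups of even rank, with trivial splitting characters. Order the $\lambda_i$ decreasingly. Let $a$ of them be positive and $b$ negative. The archimedean statement below holds for one of the two choices of orientation, which we fix.

\begin{fact}\label{theta}
(a) At a non-split prime $p$ there is exactly one skew-Hermitian space $W_p$ of dimension $2n$ to which $\sigma_p$ lifts. The lift to $W_p\oplus\mathbb H$, with $\mathbb H$ the hyperbolic plane, has the parameter of $\Pi_p$ plus $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ (\cite[\S4]{GI}, \cite[Theorem 4.3]{AG}). At a split prime the lift to rank $2n+2$ is induced from $\sigma_p$ and the trivial representation of $\GL_2$ \cite{Mi}. By the epsilon dichotomy, the $W_p$ are the localisations of a global space of signature $(a,b)$ if and only if $\epsilon(\Pi)=1$.

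(b) The representation $\sigma_\infty$ lifts to $U(a',b')$ if and only if at most $a'$ of the numbers $\lambda_i+i-n-\half-\half(a'-b')$ are positive and at most $b'$ are negative. The lift is a lowest weight module \cite{KV}.

(c) Suppose the global lifts of $\sigma$ to all smaller spaces in a Witt tower vanish. Then the lift to the space of dimension $r$ is cuspidal. If $r<2n$, it vanishes unless $L(s,\Pi)$ has a pole. If $r=2n$, it vanishes unless $L(\half,\Pi)\ne0$. If $r=2n+2$, its inner products are a non-zero constant times $L(\frac32,\Pi)$ times normalised local zeta integrals. At a finite place these integrals are not identically zero when the local lift is non-zero \cite{Ya,GQT}.
\end{fact}

\begin{lemma}\label{cuspform}
Under the hypotheses of Theorem~\ref{converse}, there is a $\Theta$ of rank $2n+2$ as in Lemma~\ref{approximate}, with $\rho_\infty=\rho_\Pi\oplus L\oplus L(1)$ and with a refinement of the form $(1,\dots,\half)$.
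\end{lemma}

\begin{proof}
By (a) there is a global space $W'$ with localisations $W_p\oplus\mathbb H$. Its signature is $(a+1,b+1)$ if $\epsilon(\Pi)=1$, and $(a+2,b)$ if $\epsilon(\Pi)=-1$. The numbers in (b) are non-increasing in $i$. In the first case those with $i=a$ and $i=a+1$ are $\lambda_a-\half\ge0$ and $\lambda_{a+1}+\half\le0$. In the second case they are $\lambda_a-\frac32\ge0$ and $\lambda_{a+1}-\half<0$. So all local lifts to $W'$ are non-zero.

Since $L(s,\Pi)$ is entire and vanishes at $\half$, the global lifts to the smaller spaces in the tower of $W'$ vanish. The zeta integral at infinity is an integral of matrix coefficients over a compact group. It is not identically zero, because $\sigma_\infty$ occurs in the Weil representation. As $L(\frac32,\Pi)\ne0$, the lift to $W'$ is non-zero and cuspidal.

Let $\Theta$ be an irreducible constituent of it. Its local components are described by (a) and (b). The refinement is a shuffle of $(1,\half)$ with a refinement of $\Pi_\fp$.
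\end{proof}

\noindent{\bf Proof of Theorem~\ref{converse}.}
Put $\rho=\rho_\Pi$ and $r=2n+2$, and apply Lemma~\ref{approximate} to this $\Theta$. The trivial representation occurs once in $\rho_\infty$. After passing to a subsequence, let $U_j$ be the irreducible summand of $\rho_j$ whose limits contain it.

We claim that $\dim U_j>1$. If $U_j$ were a character, it would be an algebraic Hecke character of weight $-1$. The conjugate of $U_j^*(1)$ would then be a summand of $\rho_j$ with the same Hodge--Tate weights as $U_j$. The weights of $\rho_j$ are distinct, so the two would be equal. In the limit we would get $L\cong L(1)$, which is false.

Choose $e\in L[G_K]$ acting as $1$ on $L$, and as $0$ on $\rho$ and $L(1)$. For large $j$ it has an eigenvector $v_j\in U_j$ whose eigenvalue tends to $1$. Let $U$ be a limit of the $U_j$, formed with the lattices generated by the $v_j$. By Nakayama's lemma, $U$ is generated by a vector fixed by $e$. So its only simple quotient is $L$. As $\dim U>1$, it has a quotient that is a non-split extension
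\begin{equation}\label{extension}
0\to\rho'\to U'\to L\to0,\qquad\rho'=\rho\ \text{ or }\ L(1).
\end{equation}

The twist $\rho_j(k_1^{(j)})$ has non-negative weights at $\fp$. So Fact~\ref{periods} applies to the irreducible summand that carries the eigenvalue $\varphi_1^{(j)}$. After untwisting, it shows that every limit of that summand has $\varphi_1=1$ as an eigenvalue on $\Dc$. By purity, neither $\rho$ nor $L(1)$ has this eigenvalue. So the summand is $U_j$, and $\Dc(U)\to\Dc(L)$ is onto. Thus the class of (\ref{extension}) lies in $H^1_f$ at $\fp$.

At $\bar\fp$ the smallest weight of $\rho_j$ is $-1-k_r^{(j)}$, and the corresponding eigenvalue is $(2\varphi_r^{(j)})^{-1}$. Since $(2\varphi_r)^{-1}=1$, the same argument applies there.

Suppose that $\rho'=L(1)$. If (\ref{extension}) were ramified at a place not above $2$, then a limit of the $\rho_j$ having $U$ as a summand would have monodromy of larger rank there than $\rho_\infty$. Lemma~\ref{approximate}(3) excludes this. So the class lies in $H^1_f(K,L(1))=\cO_K^\times\otimes L=0$, a contradiction.

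Hence $\rho'=\rho$. By purity $H^1(K_v,\rho)=0$ for $v\nmid2$, so (\ref{extension}) is a non-zero element of $H^1_f(K,\rho)$. \hfill$\square$

\section{Parity and non-vanishing}

Call a self-dual cuspidal representation $\pi$ of $\GL_{2n}(\A_\Q)$ {\em good} if it satisfies the three conditions of the introduction. Thus its archimedean exponents are distinct elements of $\half+\Z$, it is a twist of the Steinberg representation at an odd prime $\ell$, and $\pi_2$ has an Iwahori-fixed vector. These conditions are preserved by twisting by $\chi_d$ with $d\equiv1\bmod4$.

Let $V$ be the $2$-adic representation of $G$ attached to $\pi|\cdot|^{1/2}$. It is pure of weight $-1$, and $V\cong V^*(1)$. Its monodromy at $\ell$ is a single Jordan block of even size. So $V$ is absolutely irreducible and its pairing is alternating. Hence $V$ is admissible. Exactly $n$ of its Hodge--Tate weights are negative.

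\begin{prop}\label{parity}
Let $\pi$ be good, and let $K$ be an imaginary quadratic field in which $2$ splits and $\ell$ does not. Let $\Pi$ be the base change of $\pi$ to $K$. There are an admissible representation $V'$ and a finite set $S$ with the following property. If $d>1$ is squarefree and a square at every place of $S$, and $\dim H^1_f(\Q,V'_d)\le1$, then
$$(-1)^{\dim H^1_f(K,V_d)}=\epsilon(\Pi).$$
\end{prop}

\begin{proof}
The representation $\Pi$ satisfies the standing hypotheses, and $\rho=\rho_\Pi$ is the restriction of $V$. Choose $a\in\{0,1\}$ with $(-1)^{a-n}\epsilon(\Pi)=-1$. Apply Lemma~\ref{approximate} to the descent $\sigma$, with any refinement. We choose the $k^{(j)}$ so that exactly $a$ entries are negative, all entries tend to infinity in absolute value, and $k_1^{(j)}+k_{2n}^{(j)}\ne-1$.

By part (3) of that lemma, $\Pi_j$ satisfies the standing hypotheses. The weights of $\rho_j$ at $\fp$ and $\bar\fp$ differ, so $\Ind_K^\Q\rho_j$ is absolutely irreducible. We shall take $V'=\Ind_K^\Q\rho_j$ for a large $j$. Let $S$ consist of $2$, $\infty$ and the primes at which $K$, $\rho$ or some $\rho_j$ ramifies.

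{\em Root numbers.} Use an additive character of $\A_K/K$ that is trivial on $\A_\Q$. The local constants above a split prime cancel, and those at the other places are signs. The archimedean one is $-1$ to the number of negative weights \cite{GGP}.

At a non-split prime, the Weil--Deligne representation of $\rho_j$ has the same restriction to inertia as that of $\rho$ for large $j$. The rank of the monodromy on each inertial isotypic part can only drop in the limit, and by Lemma~\ref{approximate}(3) the total rank does not drop. So each of these ranks is eventually that of $\rho$. With these data fixed, the local constant varies continuously with Frobenius, so it too is eventually that of $\rho$. Hence
$$\epsilon(\Pi_j)=(-1)^{a-n}\epsilon(\Pi)=-1.$$
Twisting by $\chi_d$ changes nothing at $S$. At an inert prime outside $S$ it multiplies the local constant by the $2n$th power of a sign and by a value of the determinant, which is trivial there. So $\epsilon(\Pi_j\otimes\chi_d)=-1$, and Theorem~\ref{converse} gives
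\begin{equation}\label{nonzero}
H^1_f(K,\rho_{j,d})\ne0 .
\end{equation}

{\em Lattices.} After a ramified extension of $L$, the representation $V$ has a self-dual stable lattice $T$. As $\rho$ is irreducible, we may choose lattices $T_j$ in $\rho_j$ converging to $T$. Consider the equivariant $L(1)$-valued forms on $\Ind\,\rho_j$ for which the two $G_K$-summands are isotropic. They make up a line, so a generator is symmetric or alternating. Primitive generators converge, along a subsequence, to the corresponding form on $\Ind\,T$, which is perfect and alternating. So for large $j$ the same is true of $\Ind\,T_j$, and $V'$ is admissible.

{\em A change of local conditions.} Let $\rho'$ be $\rho$ or $\rho_j$. Let $s(\rho'_d)$ be the dimension of the space of classes in $H^1(K,\rho'_d)$ that vanish at $\fp$, with no condition at $\bar\fp$. The quadratic space $H^1(K_\fp,\rho')\oplus H^1(K_{\bar\fp},\rho')$ contains three Lagrangian subspaces: the image of global cohomology, the second summand, and the sum of the two $H^1_f$. For three Lagrangians, the codimensions of the three pairwise intersections have even sum. Also $\dim H^1_f(K_\fp,\rho')$ is the number of negative weights. Therefore
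\begin{equation}\label{change}
\dim H^1_f(K,\rho_d)\equiv s(\rho_d)+n,\qquad\dim H^1_f(K,\rho_{j,d})\equiv s(\rho_{j,d})+a\pmod2.
\end{equation}

{\em Comparison.} We claim that for large $j$ we have $s(\rho_d)\equiv s(\rho_{j,d})\bmod2$ for all $d$ at once. Let $A$ be the quotient of $\rho'_d$ by its lattice. Let $\mathcal S\subset H^1(K,A)$ consist of the classes that lie in the image of $H^1(K_{\bar\fp},\rho'_d)$ at $\bar\fp$ and vanish at all other places. Its corank is $s(\rho'_d)$.

By \cite{Fl}, the quotient of $\mathcal S$ by its divisible part has a non-degenerate skew-symmetric pairing. The self-pairing of any element is killed by $2$. So the finite summands of any given length that are not killed by $2$ are even in number. Hence the parity of $s(\rho'_d)$ is determined by $\mathcal S[4]$.

Now $\mathcal S[4]$ is the quotient of a subgroup of $H^1(K,A[4])$ by the image of $H^0(K,A)\subset A[2]$. That subgroup is defined by the following local conditions.
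\begin{itemize}
\item At places away from $S$ and $d$, the unramified classes.
\item At the other finite places $v\ne\bar\fp$, the image of $H^0(K_v,A)$.
\item At $\bar\fp$, the annihilator of the condition at $\fp$.
\end{itemize}
The groups $H^0(K_v,A)$ are killed by $2$ for $v\mid d$. For finite $v$ above $S$ they are finite and independent of $d$, and for large $j$ they are the same for $\rho_j$ as for $\rho$. So $\mathcal S[4]$ is determined by the lattice and its pairing modulo a power of $2$ that does not depend on $d$. This proves the claim.

Fix a large $j$. If $\dim H^1_f(\Q,V'_d)\le1$, then $\dim H^1_f(K,\rho_{j,d})=1$ by Shapiro's lemma and (\ref{nonzero}). By (\ref{change}) and the claim, $\dim H^1_f(K,V_d)\equiv1+a-n\bmod2$. By the choice of $a$ this is the assertion.
\end{proof}

\begin{theorem}\label{main}
Let $\pi_1,\dots,\pi_r$ be good representations, of any even degrees, with root number $+1$. Let $S$ be a finite set of places. There are infinitely many squarefree $d$, which are squares at every place of $S$, such that $L(\half,\pi_i\otimes\chi_d)\ne0$ for all $i$.
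\end{theorem}

\begin{proof}
Let $\pi$ be one of the $\pi_i$, with its $n$, $\ell$ and $V$. We have
$$\epsilon(\pi\otimes\chi_D)=\prod_v\epsilon(\pi_v\otimes\chi_{D,v})\,\chi_{D,v}(-1)^n .$$
The factor at a prime where $\pi$ is unramified is $1$. The factor at infinity is a constant times $\mathrm{sgn}(D)^n$. The factor at $\ell$ is $-1$ for exactly one of the four classes $D\in\Q_\ell^\times/\Q_\ell^{\times2}$, namely the class for which $\pi_\ell\otimes\chi_D$ is the Steinberg representation. Call that class special.

Choose squarefree $D_1=1$, $D_2>0$ and $D_3,D_4<0$, all squares at $2$ and at the ramified primes of $\pi$ other than $\ell$. We require that one of $D_1,D_2$ and one of $D_3,D_4$ be special at $\ell$, and that the other two lie in distinct non-special classes. Put $\epsilon_i=\epsilon(\pi\otimes\chi_{D_i})$. Then $\epsilon_1=1$, $\epsilon_2=-1$ and $\epsilon_3=-\epsilon_4$.

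For $i\in\{1,2\}$ and $j\in\{3,4\}$ the field $K_{ij}=\Q(\sqrt{D_iD_j})$ is imaginary, and $2$ splits in it. The prime $\ell$ splits in exactly one of these four fields, and for that one $\epsilon_i\epsilon_j=(-1)^n$. For each of the other three, apply Proposition~\ref{parity} to $\pi\otimes\chi_{D_i}$ and $K_{ij}$. We obtain three representations $V'$. Enlarge $S$ to contain the three sets given by that proposition and the primes dividing the $D_i$.

Do this for each of $\pi_1,\dots,\pi_r$. Apply Theorem~\ref{twist} to all the resulting $V_{D_i}$ and $V'$, and let $d$ be the integer it provides. We show that $L(\half,\pi\otimes\chi_d)\ne0$.

Put $r_i=\dim H^1_f(\Q,V_{D_id})\in\{0,1\}$. Twisting by $\chi_d$ does not change the $\epsilon_i$. Proposition~\ref{parity} gives $(-1)^{r_i+r_j}=\epsilon_i\epsilon_j$ for three of the four pairs $(i,j)$. These pairs connect the four indices, so $(-1)^{r_i}\epsilon_i$ is independent of $i$. Hence there are $i\in\{1,2\}$ and $j\in\{3,4\}$ with $r_i=r_j=0$, and for them $\epsilon_i=\epsilon_j$.

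Let $\Pi$ be the base change of $\pi\otimes\chi_{D_id}$ to $K_{ij}$. It has root number $\epsilon_i\epsilon_j=1$. If $\ell$ splits in $K_{ij}$, this forces $n$ to be even. So $\Pi$ satisfies the standing hypotheses. Its Selmer group has dimension $r_i+r_j=0$, and Theorem~\ref{converse} shows that
$$L(\half,\Pi)=L(\half,\pi\otimes\chi_{D_id})\,L(\half,\pi\otimes\chi_{D_jd})\ne0 .$$
In particular $\epsilon_i=1$. So $i=1$, as required.

Adding the primes of $d$ to $S$ and repeating the argument gives infinitely many $d$.
\end{proof}

\begin{cor}
Every good $\pi$ has infinitely many quadratic twists with non-zero central value.
\end{cor}

\begin{proof}
By the formula for root numbers above, some twist $\pi\otimes\chi_D$ with $D\equiv1\bmod8$ has root number $+1$.
\end{proof}

\begin{cor}
Let $f_1,\dots,f_r$ be newforms of even weights and trivial character. Suppose that the level of each is exactly divisible by some odd prime and is not divisible by $4$. Let $m_1,\dots,m_r$ be odd. Suppose that for some squarefree $d_0\equiv1\bmod4$ all the $\mathrm{Sym}^{m_i}f_i\otimes\chi_{d_0}$ have root number $+1$. Then for infinitely many squarefree $d$ none of the $L(s,\mathrm{Sym}^{m_i}f_i\otimes\chi_d)$ vanishes at its centre.
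\end{cor}

\begin{proof}
The symmetric powers are cuspidal automorphic by \cite{NT}, and their twists by $\chi_{d_0}$ are good.
\end{proof}

\end{document}
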